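# Dynamical stability of hyperkähler gravitational instantons under Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperkähler gravitational instanton, of type ALE, ALF, ALG, ALG\*, ALH or ALH\*, is dynamically stable under Ricci flow, with no symmetry assumption. The same holds for every complete noncompact hyperkähler 4-manifold of bounded geometry. For ALF spaces the perturbation may decay at any positive polynomial rate. In particular, Taub–NUT is an attractor, and its basin contains neighbourhoods of the large symmetric data studied by Di Giovanni.

## 1. Introduction

A *gravitational instanton* here is a complete, noncompact, nonflat hyperkähler 4-manifold with $\int|\mathrm{Rm}|^2<\infty$. Sun and Zhang [SZ] showed that each has one of the six types above. All types except ALE have less than Euclidean volume growth. "The Ricci flow" means the unique complete solution of bounded curvature [Sh, CZ].

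### Previous results

Stability of compact Ricci-flat metrics was studied by Šešum [Se] and Haslhofer–Müller [HM]. For ALE spaces there are stability theorems of Deruelle–Kröncke [DK], Kröncke–Petersen [KP], Deruelle–Ozuch [DO] and Stolarski–Waldron [SW].

In the ALF case, Di Giovanni [DG] proved convergence to Taub–NUT for a class of $U(2)$-invariant metrics on $\mathbb R^4$ with monotone warping functions. Hughes [Hu] used this to construct a $U(2)$-invariant flow with surgery that converges to Taub–NUT.

Without symmetry, Kim and Ozuch [KO] showed that the flow preserves ALF asymptotics, and that the Kerr, Taub-Bolt and Chen–Teo metrics are dynamically unstable. Ozuch [Oz] showed that a Ricci-flat ALF metric with a bounded Killing field is *linearly* stable exactly when it is locally hyperkähler.

To my knowledge, nonlinear stability without symmetry was not known for any non-ALE gravitational instanton, including Taub–NUT.

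### New results

Let $(M^4,\hat g)$ be complete, connected, noncompact and hyperkähler, and let $V(x,r)$ be the volume of its balls. Assume there are a constant $\Lambda$ and a 1-Lipschitz function $\rho\ge1$ with
$$|\mathrm{Rm}|\le\Lambda\rho^{-2},\qquad V(x,\rho(x))\ge \rho(x)/\Lambda. \tag{H}$$
Put $\|h\|_{k,\delta}=\sup_M\sum_{j\le k}\rho^{\delta+j}|\hat\nabla^jh|$.

Every gravitational instanton satisfies (H) with $\rho=1+d(o,\cdot)$. The curvature bound is due to Cheeger and Tian [CT]. The volume bound follows from volume doubling and the Calabi–Yau inequality
$$V(x,R)\ge c\,(R/r)\,V(x,r)\qquad(R\ge r),\tag{1}$$
which holds with $c=c(n)$ on complete noncompact manifolds with $\mathrm{Ric}\ge0$.

If $\hat g$ has bounded curvature and positive injectivity radius, then (H) holds with $\rho\equiv1$. In this case nothing is assumed about the topology or the asymptotic geometry.

**Theorem A.** *Assume (H) and let $0<\delta\le\frac12$. There are $\varepsilon_0,C>0$, depending only on $\Lambda$ and $\delta$, with the following property. Let $g_0$ be a smooth metric with*
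$$\varepsilon:=\|g_0-\hat g\|_{L^2}+\|g_0-\hat g\|_{3,\delta}\le\varepsilon_0 .$$
*Then the Ricci flow $g(t)$ from $g_0$ exists for all $t\ge0$. There are diffeomorphisms $\Phi_t$ such that*
$$\|\Phi_t^*g(t)-\hat g\|_{L^2}+\|\Phi_t^*g(t)-\hat g\|_{2,\delta}\le C\varepsilon,$$
*and $\Phi_t^*g(t)$ converges in $C^\infty_{\rm loc}$ to a hyperkähler metric as $t\to\infty$. If $\rho$ is proper, the convergence holds in $C^k(M)$ for every $k$.*

On an ALF space, a perturbation of size $1/r$ is not in $L^2$. The next theorem allows much slower decay.

**Theorem B.** *Let $(M,\hat g)$ be an ALF gravitational instanton, and let $2\le p<\infty$ and $2\le q<3$. There are $\varepsilon_0,\nu>0$ with the following property. Let $g_0=\hat g+h$ be smooth with*
$$\varepsilon:=\|h\|_{C^3}+\|h\|_{L^p}+\|\hat\nabla h\|_{L^q}\le\varepsilon_0 .$$
*Then the Ricci flow from $g_0$ exists for all $t\geq 0$. There are diffeomorphisms $\Phi_t$ and an ALF hyperkähler metric $g_\infty$ such that, for all $k$ and all $t\ge1$,*
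$$\|g_\infty-\hat g\|_{C^k}\le C_k\varepsilon,\qquad \|\Phi_t^*g(t)-g_\infty\|_{C^k}\le C_k\varepsilon\, t^{-\nu}.$$
*Moreover $g_\infty-\hat g\to0$ at infinity. If $\hat g$ is Taub–NUT, then $g_\infty$ is isometric to $\hat g$.*

Given any $\delta>0$, this applies when $\|h\|_{3,\delta}$ is small, with $\rho=1+d(o,\cdot)$: take $p\delta>3$ and $q(1+\delta)>3$.

We also obtain a large-data result. Split the round metric on $S^3$ as $g_H+g_V$, where $g_V$ is the part along the Hopf fibres. Di Giovanni's asymptotically flat metrics of mass $m>0$ are the complete metrics $ds^2+b^2g_H+c^2g_V$ on $\mathbb R^4$ with
$$c\le b,\qquad b_s,c_s\ge0,\qquad \lim_{s\to\infty}c=1/m,\qquad |\mathrm{Rm}|=O(s^{-2-\kappa})\ \text{ for some }\kappa>0 .$$

**Corollary C.** *Let $g_*$ be such a metric, with every covariant derivative of its curvature bounded, and let $\delta>0$. Let $g_0$ be any smooth metric for which $\|g_0-g_*\|_{3,\delta}$ is sufficiently small, the norm being defined by $g_*$ and $\rho=1+s$. Then the Ricci flow from $g_0$ is immortal. Modulo diffeomorphisms, it converges in every $C^k(\mathbb R^4)$, at a polynomial rate, to the Taub–NUT metric of mass $m$.*

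### Method

We evolve a frame of $\Lambda^+$ by the harmonic section flow along the Ricci flow. This coupled system is the Ricci-harmonic flow of $SU(2)$-structures; see [FS, Dw, FF]. Three facts drive the proofs.

1. The torsion of the frame satisfies a scalar heat inequality in which $W^-$ does not appear. Hence $W^+$ and the scalar curvature decay integrably in time. The decay of self-dual curvature plays a similar role for Yang–Mills flow in [DW].
2. In a suitable gauge, the wedge product gives an almost monotone energy. This requires no Hardy inequality and no knowledge of the moduli space.
3. On an ALF space, an $L^p$ estimate for $d^+$ shows that the Ricci tensor is integrable in time after subtracting a Lie derivative. On multi-Taub–NUT this Lie derivative corresponds to translating the centres.

## 2. Frames and torsion

Indices $i,j,k$ run over $1,2,3$ and are summed when repeated. We identify vectors with 1-forms and write $S$ for the scalar curvature.

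A *frame* is a triple $\omega=(\omega_i)$ of 2-forms that equals $(e^{01}+e^{23},\,e^{02}+e^{31},\,e^{03}+e^{12})$ in some coframe at each point. It determines a metric $g$ and trivializes $\Lambda^+$. The operators $J_i\alpha=*(\omega_i\wedge\alpha)=\iota_\alpha\omega_i$ are orthogonal almost complex structures with $J_1J_2=J_3$. For a 3-form $\psi$,
$$\psi\wedge\alpha=\langle *\psi,\alpha\rangle\,dV,\qquad d\psi=-\operatorname{div}(*\psi)\,dV .$$

The *torsion* $A=(A_i)$ is the connection form of $\Lambda^+$:
$$\nabla\omega_i=\epsilon_{ijk}A_j\otimes\omega_k,\qquad F_i:=dA_i-\tfrac12\epsilon_{ijk}A_j\wedge A_k=\mathcal R\omega_i .$$
Here $\mathcal R$ is the curvature operator. Thus $F_i^+=P_{ij}\omega_j$, where $P=W^++S/12$ is symmetric with trace $S/4$, and $F^-$ represents the traceless Ricci tensor. If $A=0$, then $g$ is hyperkähler.

Set
$$\theta=J_iA_i,\qquad D_i=*d\omega_i,\qquad \phi_i=\operatorname{div}A_i,\qquad z=(|P|^2+|\phi|^2)^{1/2}.$$
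The quaternion relations and $d^2=0$ give
$$D_i=\epsilon_{ijk}J_kA_j=A_i+J_i\theta,\quad J_iD_i=-2\theta,\quad |D|^2=|A|^2+|\theta|^2,\quad\operatorname{div}D_i=0. \tag{2}$$
In particular $d\omega$ determines $A$ linearly.

Expanding $d(\alpha\wedge\omega_k)$ gives, for any 1-form $\alpha$,
$$\begin{aligned}d^+\alpha&=-\tfrac12\operatorname{div}(J_k\alpha)\,\omega_k+O(|A||\alpha|),\\ d^+(J_i\alpha)&=\tfrac12(\operatorname{div}\alpha)\,\omega_i-\tfrac12\epsilon_{ijk}\operatorname{div}(J_j\alpha)\,\omega_k+O(|A||\alpha|).\end{aligned}\tag{3}$$
From (2) and (3),
$$S=-2\operatorname{div}\theta+O(|A|^2),\qquad \phi_i=-\operatorname{div}(J_i\theta).\tag{4}$$

For a time-dependent vector field $X$, consider the flow of frames
$$\partial_t\omega_i=-2F_i^--\tfrac S2\omega_i+\epsilon_{ijk}\phi_j\omega_k+\mathcal L_X\omega_i .\tag{5}$$
The first two terms result from moving the coframe by $\partial_te^a=-\mathrm{Ric}(e^a)$, and the third is a rotation. Hence $\partial_tg=-2\mathrm{Ric}+\mathcal L_Xg$. Solutions for different $X$ differ by diffeomorphisms. By Cartan's formula, (5) can be written
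$$\partial_t\omega_i=dB_i+Z_{ij}\omega_j+O(|A|^2+|A||X|),\tag{6}$$
where
$$B_i=J_iX-2A_i,\qquad Z_{ij}=2P_{ij}-\tfrac S2\delta_{ij}+\epsilon_{ikj}\phi_k,\qquad |Z|\le Cz .$$

Write $\Box=\partial_t-\Delta_g-X\cdot\nabla$ and $\Delta_d=-(dd^*+d^*d)$.

**Proposition 1.** *Along (5), with a universal constant $C$,*
$$\Box|A|^2\le-|\nabla A|^2+C|A|^4,\qquad \Box z^2\le Cz\,(|\nabla A|^2+|A|^4).\tag{7}$$

*Proof.* We may take $X=0$. Extend the Levi-Civita connection to space-time by $\nabla_tv=\partial_tv-\mathrm{Ric}(v)$. The variation formula for the Christoffel symbols and the contracted Bianchi identity give
$$\langle R(\partial_t,u)v,w\rangle=\nabla_w\mathrm{Ric}(u,v)-\nabla_v\mathrm{Ric}(u,w)=\sum_a\langle(\nabla_aR)(e_a,u)v,w\rangle .$$
The induced connection on $\Lambda^+$ has connection form $A+\phi\,dt$. Let $\times$ be the cross product in the index $i$, and let $\nabla^A=\nabla-A\times$. The identity becomes
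$$\partial_tA=d\phi+\phi\times A+G,\qquad G_b=\textstyle\sum_a\nabla^A_aF_{ab}.$$
Expanding $G$ gives
$$\partial_tA=\Delta_dA+A*\nabla A+A*A*A,\tag{8}$$
where $*$ between tensors denotes a contraction. In $\partial_t|A|^2$, the Ricci term from Bochner's formula cancels the one from $\partial_tg^{-1}$. Young's inequality now gives the first assertion.

The Bianchi identity says that $F^+$ and $F^-$ have the same covariant divergence, so $|G|\le C|\nabla P|$. Also $\sum_b\nabla^A_bG_b=0$. Taking the divergence of the equation for $A$, and using $g^{ab}\partial_t\Gamma^c_{ab}=0$, we obtain
$$(\partial_t-\Delta)\phi=\textstyle\sum_a A_a\times(G_a-\nabla_a\phi)+2\langle\mathrm{Ric},\nabla A\rangle .$$
In Hamilton's equation for the self-dual block of $\mathcal R$ [Ha], the reaction term is quadratic in that block and the mixed block. Thus $|(\nabla_t-\Delta)P|\le C|F|^2$.

Put $\Theta=|\nabla A|^2+|A|^4$. Then $|F|^2+|\mathrm{Ric}|^2+z^2\le C\Theta$, and
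$$\Box z^2\le-2|\nabla P|^2-2|\nabla\phi|^2+Cz|A|\,(|\nabla P|+|\nabla\phi|)+Cz\Theta\le Cz^2|A|^2+Cz\Theta .$$
Finally $z|A|^2\le C\Theta$. ∎

**Lemma 2.** *Consider a complete solution of (5) with bounded curvature and bounded $X$. Suppose that $|A|\le a$ and $z\le1/t'$ at all times $t'\in[t/2,t]$, and that $a^2t\le1$. Then $z(\cdot,t)\le Ca/\sqrt t$.*

*Proof.* By (7) and $z^2\le C\Theta$, a large universal constant $N$ satisfies
$$\Box\big((t'-t/2)z^2+N|A|^2\big)\le CNa^4 .$$
The maximum principle gives $\frac t2z^2\le Na^2+CNa^4t$ at time $t$. ∎

## 3. A gauge and an energy inequality

Fix a parallel frame $\hat\omega$ for $\hat g$, and put $\sigma=\omega-\hat\omega$. Near $\hat\omega$, frames are cut out by the five equations saying that the matrix $(\omega_i\wedge\omega_j)$ is a multiple of the identity. Therefore
$$\sigma_i=\sigma_i^-+\tau_i+O(|\sigma|^2),\qquad\tau_i=\tfrac12f_0\hat\omega_i+\tfrac12\epsilon_{ijk}f_j\hat\omega_k. \tag{9}$$
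Here $\sigma^-$ and $\tau$ are $\hat g$-orthogonal projections of $\sigma$. The remainder is the traceless symmetric part of $\sigma^+$. It is a smooth function of $\xi=(\sigma^-,f_0,\dots,f_3)$, which we use as a coordinate on the space of frames.

In Sections 3–5 we choose the gauge
$$X=U-2\theta,\qquad U=df_0+J_idf_i.\tag{10}$$
Let $Y=(A,df_0,\dots,df_3)$. By (2) and the quaternion relations,
$$B_i=J_iU-2D_i,\qquad *d\tau_i=\tfrac12(J_iU+df_i)+O(|\sigma||Y|).\tag{11}$$

**Lemma 3.** *In the gauge (10), the flow takes the form*
$$\partial_t\xi=\hat\Delta_d\xi+Q_1(\xi)*\hat\nabla^2\xi+Q_2(\xi)*\hat\nabla\xi*\hat\nabla\xi,\tag{12}$$
*where $Q_1,Q_2$ are universal smooth maps and $Q_1(0)=0$.*

*Proof.* The tensors $A$, $X$ and $\nabla-\hat\nabla$ are linear in $\hat\nabla\xi$, with coefficients that are universal functions of $\xi$. So it suffices to compute the linearization at $\xi=0$.

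By (3)–(5), its self-dual part is
$$\partial_tf_0=\operatorname{div}X-S=\operatorname{div}U=\Delta f_0,\qquad \partial_tf_j=2\phi_j-\operatorname{div}(J_jX)=-\operatorname{div}(J_jU)=\Delta f_j .$$
By (11), to first order $B_i=-df_i-2*d\sigma_i^-$. Hence $\partial_t\sigma_i^-=d^-B_i=-2d^-d^*\sigma_i^-=\Delta_d\sigma_i^-$. ∎

**Proposition 4.** *There is a universal $\eta>0$ with the following property. If a solution of (12) is bounded in $C^2$ and satisfies $|\xi|\le\eta$ on $[0,T]$, then*
$$\|\sigma(T)\|_{L^2}^2+\int_0^T\!\!\int_M|Y|^2\le C\|\sigma(0)\|_{L^2}^2\exp\Big(C\int_0^T\sup_Mz\,dt\Big).$$

*Proof.* Consider the 4-form $e=3\tau_i\wedge\tau_i-\sigma_i\wedge\sigma_i$. By (9),
$$e=\big(2|\tau|^2+|\sigma^-|^2+O(|\sigma|^4)\big)\,d\hat V,$$
so $e$ is comparable to $|\sigma|^2d\hat V$. Since $\tau$ is a fixed orthogonal projection of $\sigma$ and is $\hat g$-self-dual,
$$\tfrac12\partial_te=(3\tau_i-\sigma_i)\wedge\partial_t\sigma_i .$$

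We omit $dV$ from the notation. Write $\equiv$ for equality up to terms of the form
$$d\big(O(|\sigma||Y|)\big)+O(|\sigma||Y|^2+z|\sigma|^2).$$
For $a,b\in\{0,\dots,3\}$ we have $\langle J_kdf_a,df_b\rangle=df_a\wedge df_b\wedge\omega_k\equiv0$. With $|df|^2=\sum_{i=1}^3|df_i|^2$, it follows that
$$|U|^2\equiv|df_0|^2+|df|^2,\qquad\langle J_idf_i,U\rangle\equiv|df|^2 .$$
Also $\langle df_i,D_i\rangle\equiv0$, because $\operatorname{div}D_i=0$.

Let $\gamma$ be either $\sigma$ or $\tau$. Then $\gamma_i\wedge\omega_j=f_0\delta_{ij}+\epsilon_{ikj}f_k+O(|\sigma|^2)$. By (4),
$$Z_{ij}\,\gamma_i\wedge\omega_j\equiv-Sf_0+2\phi_kf_k\equiv-2\langle\theta,U\rangle .$$
So (6) gives
$$\gamma_i\wedge\partial_t\sigma_i\equiv-\langle*d\gamma_i,B_i\rangle-2\langle\theta,U\rangle .$$
Because $\hat\omega$ is closed, $*d\sigma_i=D_i$ exactly. Using (2) and (11), we find
$$\begin{aligned}\sigma_i\wedge\partial_t\sigma_i&\equiv2|A|^2+2|\theta|^2-4\langle\theta,U\rangle,\\ \tau_i\wedge\partial_t\sigma_i&\equiv-\tfrac32|U|^2+\tfrac12\langle J_idf_i,U\rangle+\langle df_i,D_i\rangle\equiv-\tfrac32|df_0|^2-|df|^2 .\end{aligned}$$
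Consequently
$$\tfrac12\partial_te\equiv-2|A|^2-2|\theta-U|^2-\tfrac52|df_0|^2-|df|^2\le-|Y|^2 .$$

Multiply by $\chi^2$, where $\chi=\exp(-\lambda\hat d(o,\cdot))$ and $\lambda>0$, and integrate. All integrals converge, since the volume growth is polynomial. For small $\eta$ we can absorb the errors and obtain
$$\frac d{dt}\int\chi^2e\le-\int\chi^2|Y|^2+C(\lambda^2+\sup z)\int\chi^2e .$$
Apply Gronwall's inequality and let $\lambda\to0$. ∎

## 4. Two parabolic estimates

**Lemma 5.** *Assume (H), and let $0<\delta\le\frac12$. The following hold for sufficiently small $\eta=\eta(\Lambda)$.*

*(a) If $\xi_0$ is smooth and $\|\xi_0\|_{C^3}\le\eta$, then (12) has a smooth solution on $[0,1]$ with $\|\xi(t)\|_{C^2}\le C\|\xi_0\|_{C^3}$. It is unique among solutions that are small in $C^{2+\alpha,1+\alpha/2}$. If $2\le p<\infty$ and $\|\xi_0\|_{C^3}$ is small depending on $p$, then $\|\xi(t)\|_{L^p}\le C\|\xi_0\|_{L^p}$.*

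*(b) If a smooth solution satisfies $|\xi|\le\eta$ on $[0,T]$, then*
$$\|\xi(t)\|_{2,\delta}\le C\Big(\|\xi_0\|_{3,\delta}+\sup_{[0,T]}\|\xi\|_{L^2}\Big).$$
*Moreover $\|\xi(t)\|_{C^k}\le C_k\sup_{M\times[0,T]}|\xi|$ for $t\ge\frac12$.*

*Proof.* Fix $x$ and $1\le r\le\rho(x)$. Pull $r^{-2}\hat g$ back by $\exp_x$ to a ball of small radius $c(\Lambda)$. The result is Ricci-flat and has uniformly bounded geometry of all orders. We measure Hölder norms on these lifted balls.

(a) Take $r=1$. The maximum principle and Schauder estimates solve the linear equation for $\partial_t-\hat\Delta_d$ on $[0,1]$ with uniform bounds. The nonlinearity in (12) is quadratic, so the contraction principle applies.

For the $L^p$ bound, pair (12) with $\chi^2|\xi|^{p-2}\xi$ and integrate by parts. The nonlinear terms contribute $O_p(|\xi|^{p-1}|\hat\nabla\xi|^2)$ and cutoff errors, and these are absorbed. Gronwall's inequality concludes.

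(b) By interpolation, with $\partial_t\xi$ bounded through the equation, the parabolic $C^\alpha$ norm of the nonlinearity is at most $C\|\xi\|_{C^0}\|\xi\|_{C^{2+\alpha}}$. For small $\eta$ it can therefore be absorbed in the interior Schauder estimates, including those up to the initial time.

Take $r=\rho(x)$ and interpolate the $C^0$ norm against the spatial $L^2$ norm. This bounds $\sum_{j\le2}\rho^j|\hat\nabla^j\xi|(x,t)$ by $C\rho^{-\delta}\|\xi_0\|_{3,\delta}$, plus $C$ times the supremum in time of the root mean square of $\xi$ on the lifted ball.

By path lifting, the multiplicity of $\exp_x$ on the ball of radius $cr$ is at most $Cr^4/V(x,cr)$. So by (H) and volume doubling, this root mean square is at most $C\rho^{-1/2}\|\xi\|_{L^2}$. This proves the first estimate. The second is interior regularity with $r=1$. ∎

**Lemma 6.** *Let $\varrho$ be 1-Lipschitz for $\hat g$, and let $R=\sqrt t$. Suppose that on $M\times[t/2,t]$ a solution of (5) satisfies:*

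- *$\frac12\hat g\le g\le2\hat g$ and $|S|\le C_0/t$;*
- *$X$ is bounded, and $|X|\le C_0/R$ on $\{R\le\varrho\le2R\}$;*
- *$V(x,R)\ge V_0$ on $\{\varrho\le2R\}$.*

*Let $w\ge0$ be bounded, Lipschitz and integrable, with $\Box w\le C_0w/t$ weakly. Then*
$$\sup_{\varrho\le R}w(\cdot,t)\le\frac{C(C_0)}{tV_0}\int_{t/2}^t\!\int_Mw .$$
*If $\varrho\equiv0$, it suffices that the comparison of $g$ with $\hat g$ hold at each time after some diffeomorphism.*

*Proof.* Since $\hat g$ is Ricci-flat, Saloff-Coste's inequality [SC] gives
$$\|v\|_{L^4}^2\le CV(x,R)^{-1/2}\big(R^2\|\nabla v\|_{L^2}^2+\|v\|_{L^2}^2\big)$$
for $v$ supported in the ball of radius $R$ about $x$. A partition of unity gives the same inequality, with $V_0$ in place of $V(x,R)$, for all $v$ supported in $\{\varrho\le2R\}$. It passes to $g$.

Since $\partial_tdV=(\operatorname{div}X-S)\,dV$, for $m\ge2$ and a spatial cutoff $\chi$ we have
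$$\frac d{dt'}\int\chi^2w^m+\int|\nabla(\chi w^{m/2})|^2\le C\int\Big(\frac mt\chi^2+|\nabla\chi|^2+\chi|X||\nabla\chi|\Big)w^m .$$
Take cutoffs that are functions of $\varrho/R$, equal to 1 where $\varrho\le R$ and to 0 where $\varrho\ge2R$. Their supports need not be compact, because $w$ is integrable and $X$ is bounded. On the support of $\nabla\chi$ we have $|X|\le C_0/R$, so the drift term is bounded by the other two terms.

These are the two inequalities needed for Moser's iteration. It yields the $L^2$ mean value inequality, and then the $L^1$ version by the usual iteration over nested cylinders. If $\varrho\equiv0$, then $\chi\equiv1$ and both inequalities are invariant under diffeomorphisms. ∎

## 5. Proof of Theorem A

Write $g_0=\hat g(E\cdot,E\cdot)$ with $E$ symmetric and positive, and set $\omega_i(0)=\hat\omega_i(E\cdot,E\cdot)$. Then $\|\xi_0\|_{L^2}+\|\xi_0\|_{3,\delta}\le C\varepsilon$. Run the flow in the gauge (10).

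**Long-time existence.** Let $T$ be maximal such that the solution exists on $[0,T)$ and satisfies
$$|\xi|\le\eta,\qquad|A|^2+z\le(1+t)^{-1-\delta/2}.\tag{13}$$
By Lemma 5(a), $T\ge1$. The constants below do not depend on $T$.

Proposition 4 and Lemma 5(b) give
$$\|\xi(t)\|_{L^2}+\|\xi(t)\|_{2,\delta}\le C\varepsilon,\qquad\int_0^T\!\!\int_M|Y|^2\le C\varepsilon^2.\tag{14}$$
In particular $|A|+|X|\le C\varepsilon\rho^{-1-\delta}$ and $z\le C\varepsilon$.

Let $t\ge1$ and $R=\sqrt t$. Where $\rho\ge R$, we already have $|A|^2\le C\varepsilon^2t^{-1-\delta}$. Where $\rho\le2R$, (H), (1) and volume doubling give $V(x,R)\ge cR$. By (7) and (13), Lemma 6 applies to $w=|A|^2$ with $\varrho=\rho$. It gives $|A|^2\le C\varepsilon^2t^{-3/2}$ on $\{\rho\le R\}$. Combining the two regions and using Lemma 2,
$$|A|\le C\varepsilon(1+t)^{-(1+\delta)/2},\qquad z\le C\varepsilon(1+t)^{-1-\delta/2}.\tag{15}$$

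For small $\varepsilon$, (14) and (15) strictly improve (13). By Lemma 5(b), $\|\xi(t)\|_{C^k}\le C_k\varepsilon$ for $t\ge\frac12$, so Lemma 5(a) continues the solution. Hence $T=\infty$.

The field $X$ is bounded, and pulling back by the flow of $-X$ gives the Ricci flow from $g_0$. We take $\Phi_t$ to be the inverse of this family of diffeomorphisms.

**Convergence.** Every sequence $t_n\to\infty$ has a subsequence along which $\sigma(t_n)$ converges to some $\sigma'$, both in $C^\infty_{\rm loc}$ and weakly in $L^2$. By (14) and the derivative bounds, $Y=0$ in the limit. So $\hat\omega+\sigma'$ is a parallel frame. Its functions $f_a$ are constant and lie in $L^2$, so they vanish.

Let $\sigma',\sigma''$ be two such limits and put $\gamma=\sigma'-\sigma''$. The forms $\gamma_i$ are closed and lie in $L^2\cap L^\infty$. Both limits have $\tau=0$, so (9) gives
$$|\gamma^+|\le C(|\sigma'|+|\sigma''|)\,|\gamma^-|,\tag{16}$$
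where $\pm$ refers to $\hat g$. Hence
$$\gamma_i\wedge\omega_j(t)=\gamma_i^+\wedge\hat\omega_j+\gamma_i\wedge\sigma_j(t)$$
is bounded in $L^1$, uniformly in $t$.

Now pair (6) with $\gamma_i$ and integrate over $M\times[t_1,t_2]$. The term $\gamma_i\wedge dB_i$ contributes nothing, by a cutoff argument, since $\gamma$ is closed and both $\gamma$ and $B$ are square integrable. Thus
$$\Big|\int_M\gamma_i\wedge\big(\sigma_i(t_2)-\sigma_i(t_1)\big)\Big|\le C\int_{t_1}^{t_2}\Big(\sup_Mz+\int_M|Y|^2\Big)dt .$$
By (14) and (15), $\int\gamma_i\wedge\sigma_i(t)$ has a limit as $t\to\infty$. Evaluating it along the two subsequences gives
$$0=\int\gamma_i\wedge\gamma_i=\|\gamma^+\|_{L^2}^2-\|\gamma^-\|_{L^2}^2 .$$
Together with (16), this forces $\gamma=0$.

So $\omega(t)$ converges in $C^\infty_{\rm loc}$ to a parallel frame. If $\rho$ is proper, the bound $|\xi|\le C\varepsilon\rho^{-\delta}$ and interpolation give convergence in every $C^k(M)$. ∎

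## 6. Elliptic estimates on ALF spaces

We use the following consequences of the classification of ALF instantons [Mi, CC, SZ].

- Outside a compact set, $M$ (*cyclic type*) or a double cover of it (*dihedral type*) is a circle bundle over $\{r=|x|>r_0\}\subset\mathbb R^3$. It has a generator $K$ and a connection form $\vartheta$ with $\vartheta(K)=1$. For the model metric $g_{\rm mod}=|dx|^2+\vartheta^2$,
$$\nabla^kd\vartheta=O(r^{-2-k}),\qquad\nabla^k(\hat g-g_{\rm mod})=O(r^{-1-k}).$$
In particular $|\mathrm{Rm}|=O(r^{-3})$, the geometry is bounded, and $V(x,R)\ge cR^3$ for all $x$ and all $R\ge1$. Also $b_1(M)=0$.
- In the dihedral case, the deck involution covers $x\mapsto-x$ and reverses $K$ and $\vartheta$.
- In the cyclic case, $M$ is multi-Taub–NUT. Then $K$ is a global bounded Killing field, and $\hat J_iK=dx_i$ for harmonic functions $x_i$. The form $dK^\flat$ is nonzero, anti-self-dual and $O(r^{-2})$.

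In the cyclic case, fix a smooth compactly supported 2-form $\zeta$ with $\int dK^\flat\wedge\zeta=1$. In the dihedral case, put $\zeta=0$. For a 1-form $B$, set $\ell(B)=\int dB\wedge\zeta$. In this section $3<p<\infty$, and $\|\cdot\|_p$ is the $L^p$ norm.

On the end, let $\bar B$ be the average of $B$ under the circle action. Integrating Cartan's formula over the action gives
$$B=\bar B+\mathcal T(dB)+\text{an exact form},\tag{17}$$
where $\mathcal T\beta$ is an integral of translates of $\iota_K\beta$. The operator $\mathcal T$ is bounded on $L^p$ and preserves pointwise decay rates. We write $\bar B=u\vartheta+v$, where $u$ is a function and $v$ is a 1-form on the base.

**Lemma 7.** *An exact anti-self-dual form $\beta\in L^p$ with $\int\beta\wedge\zeta=0$ vanishes.*

*Proof.* The form $\beta$ is harmonic, so it is smooth and tends to 0 at infinity. Bochner's formula and the refined Kato inequality $|\nabla\beta|^2\ge\frac32|\nabla|\beta||^2$ [Sea] give
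$$(\Delta+Cr^{-3})|\beta|^{1/2}\ge0$$
on the end, wherever $\beta\ne0$.

For large $r$, both $r^{-9/10}$ and $1+r^{-1/2}$ are strict supersolutions of this operator. Apply the maximum principle to the quotient of $|\beta|^{1/2}$ by $C_1r^{-9/10}+\lambda(1+r^{-1/2})$, and let $\lambda\to0$. This gives $\beta=O(r^{-9/5})$.

Write $\beta=dB$ and use (17). Since $d\bar B=O(r^{-9/5})$, we have $du=O(r^{-9/5})$. Hence $u=c+O(r^{-4/5})$ for a constant $c$. In the dihedral case $u$ is odd, so $c=0$, and we put $\beta'=\beta$. In the cyclic case we replace $B$ by $B-cK^\flat$ and put $\beta'=\beta-c\,dK^\flat$.

In both cases we now have $u=O(r^{-4/5})$ and $dv=O(r^{-9/5})$. Integration along rays shows that $v$ is $O(r^{-4/5})$ up to an exact form. Average over the deck involution if there is one, and extend the exact corrections over $M$. We obtain a global primitive $B'=O(r^{-4/5})$ of $\beta'$. Then
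$$\int_{r\le R}|\beta'|^2=-\int_{r=R}B'\wedge\beta'=O(R^{2-13/5})\to0 .$$
So $\beta'=0$. In the cyclic case, pairing with $\zeta$ gives $c=0$. ∎

**Proposition 8.** *Let $g$ be a metric sufficiently $C^0$-close to $\hat g$. Then every bounded smooth 1-form $B$ satisfies*
$$\|dB\|_p\le C\big(\|d^{+_g}B\|_p+|\ell(B)|\big).$$

*Proof.* An estimate of this form is stable under $C^0$-small changes of metric, because $|d^{+_g}B-d^{+_{\hat g}}B|\le C|g-\hat g||dB|$; compare [DS]. A cutoff $\chi_R$ at radius $R$ has $\|d\chi_R\|_p\le CR^{-1+3/p}\to0$. So we may assume that $g=\hat g$ and that $B$ has compact support.

On $\mathbb R^4$, the estimate $\|dB\|_p\le C\|d^+B\|_p$ follows from $d^*dB=2d^*d^+B$ and the Calderón–Zygmund theorem. It follows on $\mathbb R^3\times S^1$ by lifting and using long cutoffs in the fourth variable.

*Step 1: $\|dB\|_p\le C\|d^+B\|_p$ if $B$ is supported in $\{r>R_1\}$ and $R_1$ is large.* We may use $g_{\rm mod}$, on the double cover if necessary. Averaging commutes with $d$ and $d^+$. So it suffices to treat $\bar B$ and $B'=\mathcal T(dB)$ separately.

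We have $dB'=dB-d\bar B$, and we may first replace $B$ by $B-\bar B$ in defining $B'$. Then $\|B'\|_p\le C\|dB'\|_p$. Take a partition of unity on the base at a scale $L$ with $1\ll L\ll R_1$. Over each piece, the metric is $C^0$-close to that of $\mathbb R^3\times S^1$. Summing the flat estimates gives
$$\|dB'\|_p\le C\|d^+B'\|_p+CL^{-1}\|B'\|_p,$$
and the last term is absorbed.

For $\bar B=u\vartheta+v$, the norm $|d^+\bar B|$ is a constant multiple of $|du\pm*_3(dv+u\,d\vartheta)|$. The Helmholtz projection is bounded on $L^p(\mathbb R^3)$, so
$$\|du\|_p+\|dv\|_p\le C\|d^+\bar B\|_p+C\|r^{-2}u\|_p .$$
Hardy's inequality holds because $p\ne3$ and $u\in C_c^\infty(\mathbb R^3\setminus0)$. It gives $\|r^{-2}u\|_p\le CR_1^{-1}\|du\|_p$. This completes Step 1.

*Step 2.* Cover the rest of $M$ by finitely many small coordinate balls. A partition of unity gives
$$\|dB\|_p\le C\|d^+B\|_p+C\|B\|_{L^p(\Omega)},\tag{18}$$
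where $\Omega$ is a large smooth compact domain onto which $M$ deformation retracts.

Suppose the proposition fails. Then there are compactly supported $B_n$ with $\|dB_n\|_p=1$, $\|d^+B_n\|_p\to0$ and $\ell(B_n)\to0$. After adding exact forms, $B_n|_\Omega$ is coclosed and has zero normal component on $\partial\Omega$. Since $H^1(\Omega;\mathbb R)=0$, Gaffney's inequality bounds $B_n$ in $W^{1,p}(\Omega)$.

Along a subsequence, $B_n\to B_\infty$ in $L^p(\Omega)$ and $dB_n\rightharpoonup\beta$ in $L^p(M)$. The form $\beta$ is anti-self-dual and satisfies $\int\beta\wedge\zeta=0$. It pairs to zero with all compactly supported closed forms, so it is exact. By Lemma 7, $\beta=0$.

Thus $B_\infty$ is closed and coclosed with zero normal component, so $B_\infty=0$. This contradicts (18). ∎

Put $\mathcal N(\omega)=\|\omega-\hat\omega\|_{C^3}+\|\omega-\hat\omega\|_p$.

**Lemma 9.** *There is $\eta>0$ with the following property. Let $\omega$ be a smooth frame with $\mathcal N(\omega)\le\eta$, whose metric has bounded curvature derivatives of all orders. Then there is a vector field $X(\omega)$ with*
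$$\|X\|_{C^k(g)}\le C_k\|A\|_\infty,\qquad\|d(J_iX-2A_i)\|_p\le C\big(\|z\|_p+\|A\|_\infty\|A\|_p\big).$$
*The constants $C_k$ may depend on the curvature derivative bounds. Along a path of such frames that is continuous in $L^p$ and in every $C^k$, the field $X$ is continuous in every $C^k$.*

*Proof.* We have $d^+A_i=F_i^++O(|A|^2)$. In the dihedral case, take $X=0$ and apply Proposition 8.

In the cyclic case, we first perturb the forms $dx_j$ to $g$-harmonic forms. Define an endomorphism $\mathbf a$ by $*_g\alpha=\hat*(\mathbf a\alpha)$, so that $\mathbf a-I=O(|\sigma|)$.

Let $\Pi$ be the $L^2(\hat g)$ projection onto the closure of $dC_c^\infty$. It is the composition of the Riesz transform with its adjoint. By Bakry's theorem [Ba], the Riesz transform is bounded on every $L^s$, $1<s<\infty$, when $\mathrm{Ric}\ge0$. So $\Pi$ is bounded on $L^p$. The contraction principle solves
$$\gamma_j=-\Pi\big((\mathbf a-I)(dx_j+\gamma_j)\big),\qquad\|\gamma_j\|_p\le C\eta .$$
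The form $\alpha_j=dx_j+\gamma_j$ is closed and $g$-coclosed. Local elliptic estimates bound it in every $C^k(g)$.

Since $\hat J_idx_j=-\delta_{ij}K^\flat+\epsilon_{ijk}dx_k$, we have $\ell(J_i\alpha_j)=-\delta_{ij}+O(\eta)$. Hence there are unique constants $c_j=O(\|A\|_\infty)$ for which $X=c_j\alpha_j$ satisfies
$$\ell(J_iX-2A_i)=0,\qquad i=1,2,3.$$
Because $X$ is closed and coclosed, (3) gives $d^+(J_iX)=O(|A||X|)$. Proposition 8 now gives the estimate. Each step of the construction is continuous in $\omega$. ∎

## 7. Proof of Theorem B

Put $\mu=\frac3{2q}-\frac12>0$. Since $h$ is small in $C^0$, we may increase $p$ so that
$$(1+\mu)(1-2q/p)\ge1+\mu/2 .$$

Choose the initial frame as in Section 5. Its torsion satisfies $\|A\|_q\le C\varepsilon$. By (7), $\Box|A|^q\le C|A|^{q+2}$ weakly. Therefore, in any gauge with bounded $X$,
$$\frac d{dt}\int|A|^q\,dV\le C\sup_M(|A|^2+z)\int|A|^q\,dV.\tag{19}$$
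Run (12) for unit time and then reset the clock. By Lemma 5 and (19), we may assume at $t=0$ that
$$\|\sigma\|_p+\|A\|_q\le C\varepsilon,\qquad\|\sigma\|_{C^k}\le C_k\varepsilon\quad\text{for all }k .$$

From now on, let $\omega(t)$ solve (5) with $X=0$. Its metric is the Ricci flow, and the frame solves the semilinear harmonic section flow along it. By Shi's estimates and (8), the solution continues, with all derivatives of $\mathrm{Rm}$ and $A$ bounded, as long as $\mathrm{Rm}$ and $A$ stay bounded.

**The diffeomorphisms.** Put $\Phi_0=\mathrm{id}$. For an integer $n\geq0$ and $t\in[n,n+1]$, define
$$\omega^n(t)=\Phi_n^*\omega(t),\qquad \Phi_t=\Phi_n\circ\Psi_t,$$
where $\Psi_t$ is the flow of the field $X=X(\omega^n(t))$ from Lemma 9, with $\Psi_n=\mathrm{id}$. Then $\tilde\omega(t)=\Phi_t^*\omega(t)$ satisfies
$$\partial_t\tilde\omega=\Psi_t^*\big(\partial_t\omega^n+\mathcal L_X\omega^n\big).\tag{20}$$

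Let $T>0$ be maximal such that this construction is defined on $[0,T)$ and satisfies
$$\mathcal N(\tilde\omega(t))\le\eta,\qquad\mathcal N(\omega^{\lfloor t\rfloor}(t))\le\eta,\qquad|A|^2+z\le(1+t)^{-1-\mu}.\tag{21}$$
On $[0,T)$ the metrics have uniformly bounded geometry of all orders, by (21) and Shi's estimates. The constants below do not depend on $T$.

**Decay of the torsion.** By (7), (19) and (21), $\|A\|_\infty+\|A\|_q\le C\varepsilon$. Parabolic regularity for (8) then gives $\|A\|_{C^k(g)}\le C_k\varepsilon$. The interpolation inequality $\|\nabla A\|_{2q}^2\le C\|A\|_q\|\nabla^2A\|_\infty$ gives $\|z\|_{2q}+\|F\|_{2q}\le C\varepsilon$.

For $t\ge1$, apply Lemma 6 with $w=|A|^q$, $\varrho\equiv0$ and $V_0=ct^{3/2}$. Then apply Lemma 2. We obtain
$$\|A\|_\infty\le C\varepsilon(1+t)^{-1/2-\mu},\qquad\|z\|_\infty\le C\varepsilon(1+t)^{-1-\mu}.\tag{22}$$
By Hölder's inequality and the choice of $p$,
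$$\|z\|_p+\|A\|_\infty\|A\|_p\le C\varepsilon(1+t)^{-1-\mu/2}.$$

**The speed is integrable.** By (6), (20) and Lemma 9,
$$\|\partial_t\tilde\omega\|_p\le C\varepsilon(1+t)^{-1-\mu/2},\qquad\|\partial_t\tilde\omega\|_{C^N(\tilde g)}\le C_N\varepsilon\quad\text{for all }N .$$
Interpolating on unit balls, with $N$ large depending on $k$, gives
$$\|\partial_t\tilde\omega\|_{C^k(\tilde g)}\le C_k\varepsilon(1+t)^{-1-\mu/4}.\tag{23}$$

Under (21), the $C^3$ norms defined by $\tilde g$ and by $\hat g$ are equivalent. Integrating in time therefore gives $\mathcal N(\tilde\omega(t))\le C\varepsilon$. The uncorrected speed $\partial_t\omega^n$ is $O(\varepsilon)$ in $C^3\cap L^p$, and $\omega^n(n)=\tilde\omega(n)$. So $\mathcal N(\omega^n(t))\le C\varepsilon$ for $n\le t\le n+1$, $t<T$.

Together with (22), these bounds strictly improve (21) when $\varepsilon$ is small. The flow and the construction of $\Phi_t$ then continue, so $T=\infty$.

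By induction on $k$, (23) bounds $\hat\nabla^k\tilde\omega$ uniformly in time, and hence holds in $C^k(\hat g)$ as well. Thus $\tilde\omega(t)$ converges in every $C^k$, at the rate $t^{-\mu/4}$, to a frame $\omega_\infty$. By (22) its torsion vanishes, so its metric $g_\infty$ is hyperkähler. Since $\omega_\infty-\hat\omega\in L^p\cap C^1$, it tends to 0 at infinity.

**Identification of the limit.** Let $x$ be far out on the end, and lift to the ball of radius $c\,r(x)$ in $T_xM$ by the exponential map of $\hat g$. There $g_\infty$ is Ricci-flat and $C^0$-close to the Euclidean metric. By Anderson's $\varepsilon$-regularity theorem for Einstein metrics with almost Euclidean volume [An], $|\mathrm{Rm}_{g_\infty}|=O(r^{-2})$.

So $g_\infty$ has finite energy and cubic volume growth. It is nonflat, being $C^2$-close to $\hat g$. It is therefore an ALF instanton.

Since $g_\infty-\hat g\to0$, the two metrics have the same tangent cone at infinity and the same value of $\lim R^{-3}V(o,R)$. They therefore have the same type, cyclic or dihedral, and the same asymptotic circle length. A cyclic ALF instanton on $\mathbb R^4$ is Taub–NUT, which is determined by its circle length. ∎

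## 8. Proof of Corollary C

Let $g_*(t)$ be the symmetric flow from $g_*$. Put $u=c/b$ and $y=b_s$. We use the following results of [DG, Theorem 1 and Sections 2, 3 and 5].

- The flow is immortal and has uniformly bounded curvature.
- For some $k>1$, uniformly in time, $u\le1$, $0\le y\le C$ and $0\le c_s\le Cu^k$.
- At each time, $y\to2$ and $c\to1/m$ as $s\to\infty$. On bounded time intervals, $|\mathrm{Rm}|\le Cs^{-2-\kappa}$.
- As $t\to\infty$, the functions $b$ and $c$ of $s$ converge locally smoothly to those of the Taub–NUT metric $g_{TN}$ of mass $m$.

**The symmetric flow enters the neighbourhood of Theorem B.** Fix $0<\lambda<\min(k-1,\kappa,\frac13)$, and let $L=\partial_t-\partial_s^2-(c_s/c)\partial_s$. The Ricci flow equations give
$$Lb=\frac{y^2+2u^2-4}b,\qquad Ly=\frac{y\big(4-y^2-(c_s/u)^2-6u^2\big)+4uc_s}{b^2}.$$
Put $L'=L+y(y+2)b^{-2}$. Using $u\le1/(mb)$, on $\{b\ge1\}$ we obtain
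$$|L'(y-2)|\le Cb^{-2-\lambda},$$
$$L'b^{-\lambda}=b^{-2-\lambda}\big[y(y+2)+\lambda(4-2u^2)-\lambda(\lambda+2)y^2\big]\ge2\lambda b^{-2-\lambda}.$$
On bounded time intervals $|b_{ss}|\le Cs^{-1-\kappa}$, so $|y-2|\le Cs^{-\kappa}$ there. The maximum principle therefore gives $|y-2|\le Cb^{-\lambda}$, with $C$ independent of time.

By the local convergence, there is $s_0$ such that $Cb(s_0,t)^{-\lambda}\le1$ for all large $t$. Then $y\ge1$ for $s\ge s_0$. Hence, uniformly for $s\ge s_0$ and large $t$,
$$|b_s-2|+s|c_s|+|c-1/m|\le Cs^{-\lambda}.$$
Taub–NUT satisfies the same bounds.

Identify both metrics using normal coordinates at the origin, and put $h_*(t)=g_*(t)-g_{TN}$. Then
$$|h_*|+(1+s)|\nabla h_*|\le C(1+s)^{-\lambda},$$
and $h_*(t)\to0$ locally smoothly. All derivatives of $h_*$ are uniformly bounded, by Shi's estimates applied to the sectional curvatures $-b_{ss}/b$ and $-c_{ss}/c$.

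Let $\delta'=\min(\delta,\lambda)$. Choose $p$ and $q\in[2,3)$ with $p\delta'>3$ and $q(1+\delta')>3$. By dominated convergence and interpolation,
$$\|h_*(t)\|_{C^3}+\|h_*(t)\|_p+\|\nabla h_*(t)\|_q\to0 .$$
Fix a time $T\geq1$ at which this quantity is less than $\varepsilon_0/2$, with $\varepsilon_0$ from Theorem B.

**Perturbation on $[0,T]$.** Let $\varepsilon=\|g_0-g_*\|_{3,\delta}$. Let $g=g_*(t)+v$ be the Ricci–DeTurck flow from $g_0$ with background $g_*(t)$. As in Lemma 5(a), for small $\varepsilon$ it exists on $[0,T]$, with $\|v\|_{C^2}\le C\varepsilon$ and $\|v(T)\|_{C^3}\le C\varepsilon$.

Using the background connection and curvature, the operator $\mathcal P=\partial_t-g^{ab}\nabla_a\nabla_b$ satisfies
$$\mathcal P|v|^2\le C|v|^2,\qquad\mathcal P|\nabla v|^2\le C|\nabla v|^2+C|\nabla\mathrm{Rm}|^2|v|^2 .$$
Interpolating between $|\mathrm{Rm}|\le C\rho^{-2}$ and $|\nabla^2\mathrm{Rm}|\le C$ gives $|\nabla\mathrm{Rm}|\le C\rho^{-1}$. After smoothing $\rho$, use the barriers $C\varepsilon^2e^{Ct}\rho^{-2\delta}$ and $C\varepsilon^2e^{Ct}\rho^{-2-2\delta}$. They give $\|v(T)\|_{1,\delta}\le C\varepsilon$.

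For small $\varepsilon$, the metric $g(T)$ therefore satisfies the hypothesis of Theorem B with $\hat g=g_{TN}$. ∎
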